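# Conics without points and regular realizations of $\mathrm{Sp}_4(\mathbb F_p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The group $\mathrm{Sp}_4(\mathbb F_p)$ is the spin cover of the simple group $\mathrm{PSp}_4(\mathbb F_p)$. We show that it is the Galois group of a regular extension of $\mathbb Q(z)$ for every odd prime $p\not\equiv\pm1 \bmod 24$. The same holds for $\mathrm{Sp}_4(\mathbb Z_p)$, with finitely many branch points. The extensions come from dihedral covers of a conic with no real points. The Brauer class of the conic cancels the obstruction to lifting from the simple group to its spin cover.

## 1. Overview and earlier realizations

Shih proved in 1974 that $\mathrm{PSL}_2(\mathbb F_p)$ is a regular Galois group over $\mathbb Q$ whenever one of $2,3,7$ is a nonresidue modulo $p$ [Shi74]. Its double cover is much harder. For $p\ge5$, the group $\mathrm{SL}_2(\mathbb F_p)$ is known to occur over $\mathbb Q$ only for $p=5,7,11,13,19$ (see [Kar26]). One reason is complex conjugation, which prevents the representations coming from elliptic curves from lifting. Abelian surfaces over $\mathbb Q$ have the same defect for $\mathrm{Sp}_4(\mathbb F_p)$. In that rank, however, the defect can be repaired.

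### 1.1. Summary of results

**Theorem 1.1.** *Let $p$ be an odd prime for which $2$ or $3$ is a quadratic nonresidue; equivalently, $p\not\equiv\pm1\bmod 24$. Then $\mathrm{Sp}_4(\mathbb Z_p)$ is the group of a Galois extension of $\mathbb Q(z)$ that is regular over $\mathbb Q$ and has finitely many branch points. In particular, $\mathrm{Sp}_4(\mathbb F_p)$ has a regular realization over $\mathbb Q$.*

**Corollary 1.2.** *For these $p$, the groups $\mathrm{Sp}_4(\mathbb F_p)$ and $\mathrm{Sp}_4(\mathbb Z_p)$ are Galois groups over every number field.*

This settles the Inverse Galois Problem for $\mathrm{Sp}_4(\mathbb F_p)$ on a set of primes of density $3/4$. We do not settle it for $p\equiv\pm1\bmod 24$. For those primes, §7 gives a realization over a quadratic field.

### 1.2. What was known

Jacobians of genus 2 curves realize $\mathrm{GSp}_4(\mathbb F_p)$, even with tame ramification [AV09]. Häfner [Häf92] and Reiter [Rei99] realized the simple group $\mathrm{PSp}_4(\mathbb F_p)$ regularly under congruence conditions. Zywina [Zyw14] did so for all $p\ge5$. The symplectic realizations in [TV98] and [DR00] need the rank to be large compared with the size of the field.

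Tang [Tan20] realized $\mathrm{Spin}_m(\mathbb F_p)$ for a positive density of primes when $m\ge7$ and $m\equiv0,1,7\bmod8$. He also explains why representations with distinct Hodge–Tate weights are not expected for $\mathrm{Spin}_5=\mathrm{Sp}_4$. We know of no earlier realization of $\mathrm{Sp}_4(\mathbb F_p)$ over $\mathbb Q$ for infinitely many $p$.

### 1.3. Two obstructions

The Galois action on the $p$-torsion of a polarized abelian surface over $\mathbb Q$ multiplies the Weil pairing by the cyclotomic character $\chi$. We would like to divide this action by a square root of $\chi$. Two things prevent it.

- (1.1a) $\chi$ takes nonsquare values.
- (1.1b) $\chi$ has no square root that is a character, even with larger coefficients.

We remove (1.1a) as Shih did, twisting by a similitude whose multiplier $N$ is a nonresidue. Ours is the similitude exchanging long and short roots in $B_2$ (for $N=2$) or $G_2$ (for $N=3$).

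The cure for (1.1b) uses a phenomenon found by Shimura [Shm72] and expressed through a conic by Mestre [Mes91]: an abelian surface need not have a model over its field of moduli. Treating a spin lift as a Brauer class follows Serre [Ser92, Ch. 9]. The use of covers of a conic without points, and of complex conjugation as a test for central Frattini lifts, is as in Bailey–Fried [BF02, §§4.4, 6].

§2 shows that a suitable family of dihedral covers of a conic gives a representation into $\mathrm{Sp}_4(\mathbb Z_p)$. §3 gives a test for its surjectivity. §4 and §5 construct the families, and §6 concludes.

### 1.4. Notation

Until §7, fix an odd prime $p$ and a nonresidue $N\in\{2,3\}$ modulo $p$. Put $d=(-1)^{(p-1)/2}p$.

Let $F$ be a field of characteristic 0 with absolute Galois group $G_F$. For $a\in F^*$, define $[a]:G_F\to\{0,1\}$ by $\sigma\sqrt a=(-1)^{[a](\sigma)}\sqrt a$. The cocycle
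$$e_{a,b}(\sigma,\tau)=(-1)^{[a](\sigma)[b](\tau)}$$
represents the quaternion class $(a,b)$ in $H^2(G_F,\pm1)=\mathrm{Br}(F)[2]$. For a function $f$ from $G_F$ to a group, write $\partial f(\sigma,\tau)=f(\sigma)f(\tau)f(\sigma\tau)^{-1}$.

Let $\chi:G_{\mathbb Q}\to\mathbb Z_p^*$ be the cyclotomic character and put $\psi=[d]$. Then $\chi(\sigma)$ is a square exactly when $\psi(\sigma)=0$.

## 2. Moving the spin obstruction to a conic

Let $M=1$ if $N=2$, and $M=3$ if $N=3$. Our conic is
$$B:\quad X^2+Y^2+MZ^2=0.$$
Its Brauer class $(-M,-1)$ ramifies exactly at $N$ and $\infty$. Let $R_m$ be the space of forms of degree $m$ modulo the equation of $B$. To regard a form as a function on $B$, we divide it by $Z^m$.

The function $u=(X+iY)/Z$ identifies $B_{\mathbb C}$ with $\mathbb P^1$. Multiplication by $u^m$ identifies $R_m\otimes\mathbb C$ with the polynomials in $u$ of degree at most $2m$.

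### 2.1. Two cochains

**Lemma 2.1.** *Let $a$ be a nonsquare in $F$, and let $\phi\in F(\sqrt a)^*$ have norm $\nu$. Define $s_\phi:G_F\to\{\pm1\}$ by*
$$\sigma\sqrt\phi=\begin{cases}s_\phi(\sigma)\sqrt\phi&\text{if }[a](\sigma)=0,\\ s_\phi(\sigma)\sqrt\nu/\sqrt\phi&\text{if }[a](\sigma)=1.\end{cases}$$
*Then $\partial s_\phi=e_{\nu,a}$.*

*Proof.* Apply $\sigma$ to the formula for $\tau\sqrt\phi$. If $[a](\tau)=0$, this gives $s_\phi(\sigma\tau)=s_\phi(\sigma)s_\phi(\tau)$. If $[a](\tau)=1$, the action of $\sigma$ on $\sqrt\nu$ contributes the further factor $(-1)^{[\nu](\sigma)}$. ∎

The norm of $u$ from $\mathbb Q(i)(B)$ to $\mathbb Q(B)$ is $-M$. So $s=s_u$ satisfies
$$\partial s=e_{-M,-1}.\tag{2.1}$$

**Lemma 2.2.** *Suppose $a\in\mathbb Q^*$ and $(a,d)=(N,d)$. There is a continuous function $t:G_{\mathbb Q}\to\mathbb Q_p(\sqrt N)^*$ with*
$$t^2=\chi,\qquad \partial t=e_{a,d}\,e_{-M,-1},\qquad t(\sigma)\in\sqrt N^{\,\psi(\sigma)}\,\mathbb Z_p^*.$$

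*Proof.* Squaring maps $\Lambda=\mathbb Z_p^*\cup\sqrt N\,\mathbb Z_p^*$ onto $\mathbb Z_p^*$, with kernel $\pm1$. Choose a continuous $t_0:G_{\mathbb Q}\to\Lambda$ with $t_0^2=\chi$. The class of $\partial t_0$ vanishes at a place exactly when $\chi$ lifts there to a homomorphism into $\Lambda$. It lifts at each prime other than $p$, being unramified. It does not lift at $\infty$, since it sends complex conjugation to $-1$. By reciprocity, the class ramifies exactly at $p$ and $\infty$.

The class $(N,d)$ ramifies at $p$, because $N$ is a nonresidue. It is unramified at $\infty$ and at all primes other than $p$ and $N$; for the prime 2 when $N=3$, use $d\equiv1\bmod 4$. So it ramifies exactly at $p$ and $N$.

Therefore $(N,d)+(-M,-1)$ is the class of $\partial t_0$. Multiply $t_0$ by a suitable cochain with values $\pm1$ to get $t$. The last condition follows from $t^2=\chi$. ∎

### 2.2. Twisted dihedral families

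We use a rank two $\mathbb Z_p$-module $V$ with a perfect symmetric form $(\ ,\ )$, a finite group $W\le \mathrm O(V)$, and an isometry $\theta$ of $V\otimes\mathbb Q_p(\sqrt N)$.

- (2.2a) If $N=2$, then $V=\mathbb Z_p^2$, $W$ is the group of signed permutation matrices, and $\theta=\frac1{\sqrt2}\left(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\right)$.
- (2.2b) If $N=3$, then $V$ is the sum-zero submodule of $\mathbb Z_p^3$, $W=S_3\times\{\pm1\}$, and $\theta=(c-c^{-1})/\sqrt3$ for a 3-cycle $c$.

In both cases $W$ contains $-1$, has order prime to $p$, and is absolutely irreducible on $V/pV$. Also, $\theta$ normalizes $W$, $\theta^2\in W$, and $\sqrt N\theta\in\mathrm{GL}(V)$.

**Definition 2.3.** Let $S$ be a smooth $\mathbb Q$-rational variety, and let $\mathcal D\subset S\times B$ be a divisor that is finite étale over $S$. Put $F=\mathbb Q(S\times B)$. A *twisted family* on $(S,\mathcal D)$ is a continuous function $r:G_F\to W\cup\theta W$ with these properties.

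- (2.3a) $r(\sigma)\in\theta^{\psi(\sigma)}W$, and $\partial r=e_{a,d}$ for some $a\in\mathbb Q^*$ with $(a,d)=(N,d)$.
- (2.3b) The homomorphism $rs:G_{F\bar{\mathbb Q}}\to W$ is unramified outside $\mathcal D$.
- (2.3c) On a geometric fiber over $S$, this homomorphism has image $W$, and its local monodromies $g$ satisfy $\sum\operatorname{rank}(1-g)=8$.

**Proposition 2.4.** *A twisted family gives a continuous representation $\rho:\pi_1(S)\to\mathrm{Sp}_4(\mathbb Z_p)$ of the arithmetic fundamental group. Its module is $H=H^1(\mathbb P^1,j_*\mathcal L_0)$. Here $\mathcal L_0$ is the local system defined by $rs$ on a geometric fiber, and $j$ is the inclusion of the complement of the branch points.*

*Proof.* Take $t$ from Lemma 2.2 and put $\lambda=rst$. The three coboundaries multiply to 1, so $\lambda$ is a homomorphism on $G_F$. When $\psi(\sigma)=1$, the factor $\sqrt N$ in $t(\sigma)$ combines with $\theta$. So $\lambda$ takes values in $\mathrm{GL}(V)$. It multiplies the form on $V$ by $t^2=\chi$.

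Inertia groups of prime divisors of $S\times B$ lie in $G_{F\bar{\mathbb Q}}$, where $t=1$. By (2.3b) and purity of the branch locus, $\lambda$ defines a lisse sheaf $\mathcal L$ on $(S\times B)\setminus\mathcal D$. It has a perfect symmetric pairing $\mathcal L\otimes\mathcal L\to\mathbb Z_p(1)$.

Let $\pi:S\times B\to S$ be the projection. Since $\mathcal D$ is étale over $S$, the parabolic cohomology $R^1\pi_*j_*\mathcal L$ is lisse and commutes with base change [DW06a]. Cup product gives it an alternating pairing [DW06b] with values in
$$R^2\pi_*\mathbb Z_p(1)=\mathbb Z_p.$$
This sheaf is constant, so $\pi_1(S)$ preserves the pairing exactly.

Let $C$ be the smooth projective $W$-cover of the fiber. As $p\nmid|W|$, we have $H=(H^1(C,\mathbb Z_p)\otimes V)^W$. So $H$ is free and its pairing is perfect. Since $V^W=0$, the Euler characteristic formula gives it rank $\sum\operatorname{rank}(1-g)-2\operatorname{rank}V=4$. ∎

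## 3. Four transvections suffice

Let $\Gamma\le\mathrm{Sp}(H)$ be the image of the geometric fundamental group of $S$. It is the closure of the image of $\pi_1(S(\mathbb C))$. By a *transvection with center* $\delta$ we mean a map $x\mapsto x+\epsilon\langle x,\delta\rangle\delta$ with $\epsilon\in\mathbb Z_p^*$.

### 3.1. Cycles from arcs

Identify $H$ with $(H_1(C,\mathbb Z_p)\otimes V)_W$ by Poincaré duality. Up to a unit, its pairing is the intersection pairing of chains with coefficients in $\mathcal L_0$.

Let $\gamma$ be an arc joining two branch points and avoiding the others, and let $y$ be a section of $\mathcal L_0$ along it. The chain $\gamma\otimes y$ is a cycle if $y\in(1-g)V$ for the local monodromy $g$ at each end. If $g$ has order 3, this is no condition. If $g$ is a reflection, it says that $y$ is a multiple of the *root* of $g$, a generator $\alpha$ of its $(-1)$-eigenline. Note that $(\alpha,\alpha)$ is a unit.

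The intersection number of $\gamma\otimes y$ and $\gamma'\otimes y'$ is a sum of local terms.

- (3.1a) A transversal crossing contributes $\pm(y,y')$.
- (3.1b) A common endpoint with monodromy $g$ contributes $\pm(y,y'')$, where $(1-g^{\pm1})y''=y'$.

In (3.1b), the sections are compared across one of the two sectors between the arcs. To obtain the formula, replace the end of $\gamma'\otimes y'$ by a path that circles the endpoint with coefficient $y''$, and apply (3.1a). For a reflection with $y=y'=\alpha$, the term is $\pm(\alpha,\alpha)/2$.

### 3.2. Dehn twists

A loop in $S(\mathbb C)$ moves the branch points, and so it defines a mapping class of the punctured sphere.

**Lemma 3.1.** *Suppose the monodromy at one end of $\gamma$ is a reflection $g_\alpha$ with root $\alpha$. Suppose the monodromy $g$ at the other end, transported along $\gamma$, equals $g_\alpha$ or has order 3. Let $D$ be the Dehn twist about the boundary $\kappa$ of a neighborhood of $\gamma$. If $D^4$ comes from a loop in $S(\mathbb C)$, then $\Gamma$ contains a transvection with center $\delta=\gamma\otimes\alpha$.*

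*Proof.* The monodromy $g_\kappa$ around $\kappa$ is the product of $g_\alpha$ and $g$. It is trivial or a reflection. So $D^2$ has a lift to $\mathcal L_0$ that is the identity outside an annulus around $\kappa$. Where a cycle crosses $\kappa$ with coefficient $y$, this lift adds $\pm\kappa\otimes(y+g_\kappa y)$. It therefore acts by
$$x\longmapsto x\pm2\sum_v\frac{\langle x,\kappa\otimes v\rangle}{(v,v)}\,\kappa\otimes v,$$
where $v$ runs over an orthogonal basis of the vectors fixed by $g_\kappa$. Shrinking $\kappa$ to $\gamma$ gives
$$\kappa\otimes v=\pm\gamma\otimes(1-g_\alpha)v=\pm\frac{2(v,\alpha)}{(\alpha,\alpha)}\,\delta .$$

If $g_\kappa=1$, choose a basis containing $\alpha$. Only $\alpha$ contributes. If $g_\kappa$ is a reflection, there is one $v$, and $(v,\alpha)$ is a unit. Otherwise $v \bmod p$ would be fixed by $g_\alpha$ and $g_\kappa$, hence by $g$, whereas $1-g$ is invertible. In both cases $D^2$ acts as a transvection $T$ with center $\delta$.

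The given loop also defines a lift of $D^4$ to $\mathcal L_0$. Two lifts preserving the form differ by $\pm1$, since $W$ is absolutely irreducible. So the square of the loop acts as $T^4$, which is again a transvection with center $\delta$. ∎

### 3.3. Generation

Call $\delta_1,\dots,\delta_4\in H$ a *chain* if $\langle\delta_i,\delta_j\rangle$ is a unit for $|i-j|=1$ and is zero for $|i-j|>1$.

**Lemma 3.2.** *If $\Gamma$ contains transvections whose centers form a chain, then $\Gamma=\mathrm{Sp}(H)$.*

*Proof.* The Gram determinant of the chain is $\langle\delta_1,\delta_2\rangle^2\langle\delta_3,\delta_4\rangle^2$, a unit. So the chain is a basis. A subspace of $H/pH$ invariant under the four transvections contains each $\delta_i$ that is not orthogonal to it. If it is nonzero, it contains one $\delta_i$, and then all four. Thus the transvections generate an irreducible group modulo $p$.

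McLaughlin's theorem [McL67] says that, over a field other than $\mathbb F_2$, an irreducible linear group generated by full root subgroups of transvections is special linear or symplectic. Over $\mathbb F_p$, a transvection generates its root subgroup. So $\Gamma$ maps onto $\mathrm{Sp}_4(\mathbb F_p)$.

For $k\ge1$, the $p^k$-th power of our first transvection is $1+p^k\epsilon\langle\,\cdot\,,\delta_1\rangle\delta_1$. Conjugating by $\Gamma$ replaces $\delta_1 \bmod p$ by any nonzero vector $\delta$. The maps $\langle\,\cdot\,,\delta\rangle\delta$ span the Lie algebra $\mathfrak{sp}_4(\mathbb F_p)\cong\mathrm{Sym}^2(H/pH)$. So $\Gamma$ covers each quotient of the congruence filtration. Being closed, it is the whole group. ∎

## 4. The case $N=2$

**Proposition 4.1.** *For $N=2$ there is a twisted family with $\Gamma=\mathrm{Sp}(H)$.*

The next two subsections give the proof.

### 4.1. The family

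For $(w_1,w_2)\in R_1\times R_2$, put
$$q=\tfrac12(w_1^2+\sqrt d\,w_2),\qquad \bar q=\tfrac12(w_1^2-\sqrt d\,w_2).$$
Let $S$ be the open subset of the affine space $R_1\times R_2$ where $q\bar q$ has eight distinct zeros on $B$. Those zeros form $\mathcal D$. In §4.2 we exhibit a complex point of $S$.

Choose a solution $\xi=(\xi_1,\xi_2)$ over $\bar F$ of
$$\xi_1^2+\xi_2^2=w_1,\qquad(\xi_1^2-\xi_2^2)^2=q.\tag{4.1}$$
Then $(2\xi_1\xi_2)^2=\bar q$. The group $W$ is simply transitive on the eight solutions. The rotation $\theta$, viewed as a matrix over $\mathbb Q(\sqrt2)$, carries them to the solutions with $q$ and $\bar q$ exchanged. So for $\sigma\in G_F$ there is a unique $r(\sigma)\in\theta^{\psi(\sigma)}W$ with $\sigma\xi=r(\sigma)^{-1}\xi$.

Since $\sigma(\theta)=(-1)^{[2](\sigma)}\theta$, we get
$$\sigma\tau\xi=(-1)^{[2](\sigma)\psi(\tau)}\,r(\tau)^{-1}r(\sigma)^{-1}\xi.$$
Thus $\partial r=e_{2,d}$, which is (2.3a).

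On $G_{F\bar{\mathbb Q}}$, the function $s$ is the Kummer character of $u$. So $rs$ is the monodromy of $\sqrt u\,\xi$. This vector solves (4.1) with right sides the polynomials $uw_1$ and $u^2q$. Those equations define an étale cover wherever $q\bar q\ne0$; near $u=\infty$, use $\xi/\sqrt u$ instead. This gives (2.3b).

At a simple zero of $q$ or $\bar q$, the local monodromy is a reflection. So the sum in (2.3c) is 8. We see next that the image is $W$.

### 4.2. Its monodromy

Consider the complex points with $uw_1=1$ and $u^2q=A(u)$, where $A$ is a monic quartic. Then $u^2\bar q=1-A(u)$. The local system is the pullback by $A$ of the system on $\mathbb C\setminus\{0,1\}$ given by
$$\xi_1^2+\xi_2^2=1,\qquad(\xi_1^2-\xi_2^2)^2=\eta .$$
For $0<\eta<1$, take the solution $(\cos\varphi,\sin\varphi)$ with $0<\varphi<\pi/4$. The monodromy at $\eta=0$ is then the reflection with root $\alpha=(1,-1)$. At $\eta=1$ it is the reflection with root $\beta=(0,1)$. These generate $W$.

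Take $A=u^4+\frac12$ as base point. The zeros $P_i$ of $A$ and $P_i'$ of $1-A$ alternate on a circle, in the order
$$P_1,\ P_1',\ P_2,\ P_2',\ P_3,\ P_3',\ P_4,\ P_4'.$$
Inside the circle $\mathcal L_0$ is constant. The root is $\alpha$ at each $P_i$ and $\beta$ at each $P_i'$. This completes (2.3c). Using straight chords, put
$$\delta_1=P_1P_2\otimes\alpha,\quad\delta_2=P_1'P_2'\otimes\beta,\quad\delta_3=P_2'P_3'\otimes\beta,\quad\delta_4=P_3P_4\otimes\alpha.$$
The first two chords cross, the middle two share an endpoint, and the last two cross. No other two meet. By (3.1), the consecutive intersection numbers are $\pm1,\pm\frac12,\pm1$. So these cycles form a chain.

Now move $A=u^4+\eta$ from $\eta=\frac12$ to a small positive value. The points $P_i$ approach 0 radially, while the $P_i'$ move outward. Quartics close to $u^4$ realize every braid on the four small roots, and the roots of $1-A$ hardly move. So the Dehn twists about $P_1P_2$ and $P_3P_4$ come from loops in $S(\mathbb C)$. Moving $\eta$ toward 1 does the same for the other two chords.

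Lemmas 3.1 and 3.2 give $\Gamma=\mathrm{Sp}(H)$. ∎

## 5. The case $N=3$

Here $p\ge5$, and the covers have degree three.

**Proposition 5.1.** *For $N=3$ there is a twisted family with $\Gamma=\mathrm{Sp}(H)$.*

The proof occupies the rest of this section.

### 5.1. A rational variety of binary cubics

Let $E$ be the variety of $(h_0,h_1,h_2,b_0,b_1)\in R_1^5$ satisfying this identity of quadratic forms:
$$h_1^2-4h_0h_2-b_0^2+d\,b_1^2=d\,(X^2+Y^2+3Z^2).\tag{5.1}$$
It has the rational point
$$\Bigl(Z,\ \tfrac{d+1}2Y,\ -\tfrac{3d}4Z,\ \tfrac{d-1}2Y,\ X\Bigr).$$

Points of $E$ are isometric embeddings of a nondegenerate ternary space into a nondegenerate space of dimension five. Choose the images of three orthogonal basis vectors in turn. Each ranges over a quadric, which by Witt's theorem has a point over the function field of the earlier choices. So $E$ is smooth, geometrically irreducible and $\mathbb Q$-rational.

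Put $b=b_0+\sqrt d\,b_1$, $\bar b=b_0-\sqrt d\,b_1$ and $h=h_0x^2+h_1xy+h_2y^2$. On $B$, (5.1) says $\operatorname{disc}h=b\bar b$. We consider cubics
$$f=f_0x^3+3f_1x^2y+3f_2xy^2+f_3y^3,\qquad f_i\in R_1,$$
that satisfy, on $B$,
$$h_2f_0-h_1f_1+h_0f_2=0,\qquad h_2f_1-h_1f_2+h_0f_3=0.\tag{5.2}$$
These equations say that $h$ is proportional to the Hessian
$$\operatorname{Hess}f=(f_0f_2-f_1^2)x^2+(f_0f_3-f_1f_2)xy+(f_1f_3-f_2^2)y^2$$
wherever the Hessian is nonzero.

**Lemma 5.2.** *Let $h$ have coefficients in $R_1\otimes\mathbb C$, and suppose $\operatorname{disc}h$ has four distinct zeros. Then the solutions $f$ of (5.2) form a space of dimension 2.*

*Proof.* The form $h$ is nonzero at each point of $B_{\mathbb C}=\mathbb P^1$. So (5.2) defines a surjection $\mathcal O^4\to\mathcal O(2)^2$. Its kernel $\mathcal K$ is $\mathcal O(-m)\oplus\mathcal O(m-4)$ with $0\le m\le2$. The solution space is $H^0(\mathcal K(2))$, which has dimension 2 unless $m=0$.

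If $m=0$, a nonzero constant cubic solves (5.2). Then either $h$ is everywhere a multiple of its Hessian, or the cubic is the cube of a linear form dividing $h$. In both cases $\operatorname{disc}h$ is a constant times a square. This contradicts the hypothesis. ∎

So, over the open subset of $E$ where $b\bar b$ has distinct zeros, the cubics $f$ form a vector bundle of rank 2. On it $\operatorname{Hess}f=\ell h$ with $\ell\in R_1$. The identity $\operatorname{disc}f=-27\operatorname{disc}\operatorname{Hess}f$ gives
$$\operatorname{disc}f=-27\,\ell^2\,b\bar b.\tag{5.3}$$
Let $S$ be the open subset of this bundle where $\ell b\bar b$ has six distinct zeros, and let those zeros form $\mathcal D$. The proof of Lemma 5.3 shows that $S$ is nonempty. It is then smooth and $\mathbb Q$-rational.

### 5.2. The family

Let $\varrho:G_F\to S_3$ be the action on the roots of $f$. Apply Lemma 2.1 to $b\in F(\sqrt d)$, and put
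$$r(\sigma)=\theta^{\psi(\sigma)}\varrho(\sigma)\,s_b(\sigma).$$
Here $\theta^2=-1$. Also, $\theta$ commutes with 3-cycles and anticommutes with transpositions. So, by (5.3),
$$\partial r=e_{\operatorname{disc}f,\,d}\;e_{d,d}\;e_{b\bar b,\,d}=e_{-3d,\,d}.$$
Since $(-d,d)=0$, its class is $(3,d)$. This is (2.3a).

On $G_{F\bar{\mathbb Q}}$, the homomorphism $rs$ is $\varrho$ times the Kummer character of the polynomial $ub$. That character ramifies exactly at the two zeros of $b$. So (2.3b) holds.

At a zero of $b\bar b$, the discriminant has a simple zero, and the monodromy of $\varrho$ is a transposition. At a zero of $\ell$, the discriminant has order 2 and the Hessian vanishes. So $f$ reduces there to a nonzero cube. Locally it becomes $x^3+a_1x+a_0$ with $a_0$ and $a_1$ vanishing at the point. The order of the discriminant forces $a_0$ to have order 1, so the monodromy is a 3-cycle.

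The local monodromies of $rs$ are therefore two transpositions, two negatives of transpositions, and two 3-cycles. They generate $W$, and the sum in (2.3c) is $2+2+4=8$.

### 5.3. Comparison with a Hurwitz space

Consider connected triple covers of $B_{\mathbb C}$ with two points of total ramification and four simple branch points. Divide the simple branch points into a first and a second pair. Let $\mathcal H$ be the Hurwitz space of these data. It has dimension 6. Sending a point of $S(\mathbb C)$ to the cover $f=0$, with the zeros of $b$ and $\bar b$, defines a map $S(\mathbb C)\to\mathcal H$.

**Lemma 5.3.** *The space $\mathcal H$ is connected, and the image of $\pi_1(S(\mathbb C))$ in $\pi_1(\mathcal H)$ has index at most 2.*

*Proof.* Take a point of $\mathcal H$. By Miranda's description of triple covers [Mir85], the cover is the zero locus of a binary cubic in $H^0(\mathrm{Sym}^3\mathcal E\otimes\det\mathcal E^{-1})$, unique up to $\operatorname{Aut}\mathcal E$. Here $\mathcal E$ has rank 2, and its degree is half that of the branch divisor, namely 4.

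Suppose $\mathcal E=\mathcal O(m)\oplus\mathcal O(4-m)$ with $m\le1$. Then the leading coefficient of the cubic has degree $3m-4<0$, so the cubic is reducible. This is impossible. So $\mathcal E=\mathcal O(2)^2$, and the cover is given by a cubic $f$ with coefficients in $R_1\otimes\mathbb C$, unique up to $\mathrm{GL}_2(\mathbb C)$.

The Hessian of $f$ vanishes at the two points of total ramification. So $\operatorname{Hess}f=\ell h$, where $\ell$ vanishes at those points, and (5.2) holds. Further, $\operatorname{disc}h=b\bar b$ on $B$, for complex linear forms $b,\bar b$ vanishing on the two given pairs. As quadratic forms,
$$h_1^2-4h_0h_2-b\bar b=\mu\,(X^2+Y^2+3Z^2)$$
for some $\mu\in\mathbb C$. If $\mu\ne0$, rescale $h$ and $b$ to make $\mu=d$. This gives a point of $S(\mathbb C)$ over our point of $\mathcal H$.

If $\mu=0$, then $h_1^2-4h_0h_2$ has rank at most 2. So $h_0,h_1,h_2$ are linearly dependent. Up to a scalar, such triples depend on 7 parameters. By Lemma 5.2, the corresponding cubics depend on at most 9. The group $\mathrm{GL}_2(\mathbb C)$ acts on them with finite stabilizers, so they give a subset of $\mathcal H$ of dimension at most 5.

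Thus the image of the irreducible variety $S(\mathbb C)$ is dense in $\mathcal H$, and $\mathcal H$ is connected. In a general fiber, $f$ ranges over one $\mathrm{GL}_2(\mathbb C)$-orbit. Given $f$, equation (5.1) determines $h$ up to sign. It then determines $(b,\bar b)$ up to $(\zeta b,\zeta^{-1}\bar b)$ with $\zeta\in\mathbb C^*$. So the fiber has at most two components.

Over a dense Zariski open subset of $\mathcal H$, the map is a topological fiber bundle. The fundamental group of that subset maps onto $\pi_1(\mathcal H)$. The homotopy sequence now gives the bound on the index. ∎

### 5.4. Its monodromy

Let $g=(1\,2)$. The reflections $g$ and $-g$ have roots $\alpha=(1,-1,0)$ and $\beta=(1,1,-2)$. Since $\mathcal H$ is connected, each fiber of our family is homeomorphic to the following model. It has real branch points $P_1<\dots<P_6$, and the local monodromies of $\mathcal L_0$, seen from the upper half plane, are
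$$(g,\ g,\ c,\ -g,\ -g,\ c^{-1}).$$
Let $\gamma_i$ be the segment $[P_i,P_{i+1}]$, and put
$$\delta_1=\gamma_1\otimes\alpha,\quad\delta_2=\gamma_2\otimes\alpha,\quad\delta_3=\gamma_3\otimes\beta,\quad\delta_4=\gamma_4\otimes\beta .$$

On $V$ we have $(1-c^{\pm1})^{-1}=\frac12\pm\frac16(c-c^{-1})$. Also $(c-c^{-1})\beta=\pm3\alpha$ and $(\alpha,\beta)=0$. By (3.1b),
$$\langle\delta_1,\delta_2\rangle=\pm1,\qquad\langle\delta_2,\delta_3\rangle=\pm1,\qquad\langle\delta_3,\delta_4\rangle=\pm3 .$$
Nonconsecutive segments are disjoint, so these cycles form a chain.

Let $D_i$ be the Dehn twist about $\gamma_i$. The monodromy around $\gamma_i$ has order at most 2. So the pure braid $D_i^2$ preserves the triple cover, and it comes from a loop in $\mathcal H$. A subgroup of index at most 2 contains all squares. By Lemma 5.3, then, $D_i^4$ comes from a loop in $S(\mathbb C)$.

Lemmas 3.1 and 3.2 give $\Gamma=\mathrm{Sp}(H)$. ∎

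## 6. Proof of Theorem 1.1 and Corollary 1.2

Propositions 2.4, 4.1 and 5.1 give a smooth $\mathbb Q$-rational variety $S$ and a continuous homomorphism $\rho:\pi_1(S)\to\mathrm{Sp}_4(\mathbb Z_p)$. It is surjective on the geometric fundamental group. This remains true after shrinking $S$, so we may assume $S$ is open in an affine space over $\mathbb Q$.

By Zariski's theorem of Lefschetz type [HL73], a general line $L$ gives a surjection $\pi_1((L\cap S)(\mathbb C))\to\pi_1(S(\mathbb C))$. Choose such a line defined over $\mathbb Q$. The restriction of $\rho$ to $\pi_1(L\cap S)$ is still geometrically surjective. Its kernel defines a regular Galois extension of $\mathbb Q(L)=\mathbb Q(z)$ with group $\mathrm{Sp}_4(\mathbb Z_p)$. The branch points lie in the finite set $\bar L\setminus S$. This proves Theorem 1.1.

Now let $k$ be a number field. By Hilbert's irreducibility theorem, some $k$-point of $L\cap S$ gives a specialization of $\rho$ that is onto $\mathrm{Sp}_4(\mathbb Z/p^2)$. For $p$ odd, taking $p$-th powers maps each quotient of the congruence filtration onto the next. So a closed subgroup that maps onto $\mathrm{Sp}_4(\mathbb Z/p^2)$ is all of $\mathrm{Sp}_4(\mathbb Z_p)$. This proves Corollary 1.2. ∎

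## 7. What about the other primes?

The congruence condition is needed only for (1.1a). A conic removes (1.1b) for every $p$.

**Proposition 7.1.** *For every odd prime $p$, the group $\mathrm{Sp}_4(\mathbb Z_p)$ has a regular realization over $k=\mathbb Q(\sqrt d)$.*

*Proof.* Choose $a,b\in\mathbb Q^*$ so that $(a,b)$ ramifies exactly at $p$ and $\infty$. Replace $B$ by $X^2-aY^2=bZ^2$, and $u$ by $(X+\sqrt a\,Y)/Z$. Then $\partial s=e_{b,a}$. The first paragraph of the proof of Lemma 2.2, with any nonresidue in place of $N$, gives $t$ with $t^2=\chi$ and $\partial t=e_{b,a}$.

Use the family of §4 over $k$. There $\psi=0$, so $t$ takes values in $\mathbb Z_p^*$ and $r$ is a homomorphism into $W$. Thus $rst$ is again a homomorphism into $\mathrm{GL}(V)$ with multiplier $\chi$. The rest of the argument is unchanged. ∎

For $p\equiv\pm1\bmod24$, descending this realization to $\mathbb Q$ by our method would require a similitude with another multiplier. The first case we leave open is $\mathrm{Sp}_4(\mathbb F_{23})$.
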